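\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\op}{\operatorname}
\newcommand{\Tr}{\op{Tr}}
\newcommand{\dom}{\op{dom}}
\newcommand{\ad}{\op{ad}}
\newcommand{\vol}{\op{vol}}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{questionA}{Question A}
\newtheorem*{questionB}{Question B}
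\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Nonlinear Eigenvalues, Weyl's Laws and Analytic Hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We settle two questions that depend on the existence of eigenvalues for non-selfadjoint problems. First, we show that a sub-Laplacian on a stratified Lie group of step at least $3$ is never analytic hypoelliptic. This proves Rothschild's conjecture for sub-Laplacians, and completes the classification begun by M\'etivier and Helffer. Second, we prove the conjecture of Helffer-Robert-Wang that the pencil $-\Delta+(P(x)-\lambda)^2$ has eigenvalues for every positive elliptic polynomial $P$, in every dimension. In fact, we obtain a Weyl's law for these complex eigenvalues. Both results come from a trace formula which resembles the spectral description of Connes' integral, but involves only the eigenvalues in a half-plane.
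\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a stratified Lie group with Lie algebra $\fg=\fg_1\oplus\cdots\oplus\fg_r$, and let $X_1,\ldots,X_n$ be a basis of $\fg_1$. By H\"ormander's theorem the sub-Laplacian $A=-(X_1^2+\cdots+X_n^2)$ is hypoelliptic. It is called \emph{analytic hypoelliptic} if $u$ is real analytic on every open set on which $Au$ is real analytic.

We say that $G$ is a \emph{M\'etivier group} if $r\leq 2$ and the form $\tau([X,Y])$ is non-degenerate on $\fg_1$ for all $\tau\in\fg_2^*\setminus 0$. This includes abelian groups. M\'etivier~\cite{Me} proved that on such a group every hypoelliptic homogeneous left-invariant operator is analytic hypoelliptic. Helffer~\cite{He} proved that the condition on the group is necessary when $r=2$. Rothschild~\cite{Ro} conjectured that it is necessary for all $r$ (see also~\cite[\S5.10]{BLU}). The central case of this conjecture is the following.

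\begin{questionA}
If a sub-Laplacian on $G$ is analytic hypoelliptic, must $G$ be a M\'etivier group?
\end{questionA}

Helffer~\cite{He} showed that non-analytic solutions arise from \emph{nonlinear eigenvalues}, that is, complex numbers $\lambda$ at which a certain polynomial family of operators $L(\lambda)$ fails to be injective. The difficulty is to prove that there are any. For the Engel group $L(\lambda)$ is an ordinary differential operator, and eigenvalues were found by Pham The Lai-Robert~\cite{PR}. Christ~\cite{Ch1, Ch2} treated much more general ordinary differential families. As solutions lift from quotient groups, what remains are the groups of step~$\geq 3$ with $\dim\fg_1>2$ whose maximal step~2 quotient is a M\'etivier group. For them $L(\lambda)$ is a Schr\"odinger operator in several variables, in general with a magnetic field and a non-elliptic potential (see Remark~\ref{rmk:examples}).

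We show that the answer to Question~A is yes (Corollary~\ref{cor:classification}). On each of the remaining groups we construct a solution of $Au=0$ which lies in no Gevrey class of order~$<3$. The proof also applies to positive homogeneous hypoelliptic operators of any order, under an explicit and generic condition on the principal symbol (Theorem~\ref{thm:groups} and Corollary~\ref{cor:generic}). We do not remove that condition, and so we do not prove Rothschild's conjecture for arbitrary operators.

The model nonlinear eigenvalue problem in several variables is
\begin{equation}\label{eq:model}
 L(\lambda)=-\Delta+\big(P(x)-\lambda\big)^2 \qquad \text{on $L_2(\R^d)$},
\end{equation}
where $P$ is a real polynomial of degree $m\geq 2$ whose principal part $P_m$ is positive on $\R^d\setminus 0$.

\begin{questionB}[Helffer-Robert-Wang~\cite{HRW}]
Does the pencil~(\ref{eq:model}) have eigenvalues for every $P$ and every $d$?
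\end{questionB}

For $d=1$ we refer to~\cite{PR, Ch1}, and to~\cite{Yu} for asymptotics. Chanillo-Helffer-Laptev~\cite{CHL} used Lidskii's theorem to deal with $d=2,3$ when $m$ is large enough. Helffer-Robert-Wang~\cite{HRW} settled all even dimensions and conjectured that the answer is always yes. Aboud-Robert~\cite{AR} settled $d=3$ and obtained partial results for $d=5,7$. To our knowledge the question has remained open in odd dimensions $d\geq5$, and no Weyl's law was known for $d\geq 2$.

We prove (Theorem~\ref{thm:Weyl}) that there are always infinitely many eigenvalues. Moreover, those in the upper half-plane, ordered by modulus, satisfy
\begin{equation}\label{eq:Intro.Weyl}
 \lim_{j\to\infty} j^{-\frac1\kappa}\lambda_j= v_P^{-\frac1\kappa}\exp\Big(\frac{i\pi m}{2(m+1)}\Big),
\end{equation}
where
\begin{equation}\label{eq:kappa}
 \kappa:=d\Big(1+\frac1m\Big),\qquad v_P:=(2\pi)^{-d}\vol\big\{(x,\xi);\ |\xi|+P_m(x)<1\big\}.
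\end{equation}
In particular, Question~B has a positive answer.

Our approach is related to two ideas in Ponge's account~\cite{Po} of Connes' integration. The first is that the integral of a measurable operator $T$, normal or not, is the limit of $(\log k)^{-1}\sum_{j<k}\lambda_j(T)$ (see also~\cite{LSZ}). By Connes' trace theorem it is also an integral of the symbol. Thus, a non-zero symbol integral forces eigenvalues to exist. The second is that the Weyl's laws behind the trace theorem do not require ellipticity. One adds a positive term to make the operator elliptic, and controls the change by weak Schatten class estimates.

The first idea alone does not suffice. For the pencil~(\ref{eq:model}) the two half-planes contribute $(-i)^dv_P$ and $i^dv_P$ to the integral, and these terms cancel when $d$ is odd (see Remark~\ref{rmk:Connes}). This is the obstruction met in~\cite{HRW, AR}. To separate the half-planes we work on the real axis. There the pencil is not elliptic with parameter, but it is selfadjoint and positive. In a step that resembles the second idea, we compare $L(\lambda)$ with $L(\lambda)+E$ for large $E>0$. This gives a trace formula (Proposition~\ref{prop:trace}) which expresses sums over the eigenvalues in the upper half-plane in terms of the spectra of selfadjoint operators. We evaluate it by means of Kirillov characters for Question~A, and by means of the semiclassical Weyl's law for Question~B.

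The trace formula has other antecedents. In one variable Christ~\cite{Ch1, Ch2} detected eigenvalues from the behavior of a Wronskian on the real axis. The formula is also an analogue of the Poisson formula for resonances, whose singularities were used by Sj\"ostrand-Zworski~\cite{SZ} to obtain lower bounds.

The paper has three further sections. In Section~\ref{sec:trace}, we establish the trace formula. In Section~\ref{sec:groups}, we apply it to stratified groups and answer Question~A. In Section~\ref{sec:Weyl}, we prove the Weyl's law~(\ref{eq:Intro.Weyl}) and answer Question~B.

\section{A Trace Formula for Positive Pencils}\label{sec:trace}
In this section, we relate the complex eigenvalues of a pencil to the spectra of its values on the real axis. Inner products are linear in the first variable. We write $\jb{\lambda}=1+|\lambda|$, and we denote by $\sL_p$ and $\sL_{p,\infty}$ the Schatten and weak Schatten classes.

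\subsection{Regularized determinants}
We need the following standard facts (see~\cite[Chapter~9]{Si}). Let $N\geq2$ be an integer. If $T\in\sL_N$ has eigenvalues $\mu_j$, then $\sum|\mu_j|^N\leq\|T\|_N^N$, and one sets
\begin{equation*}
 {\det}_N(1+T)=\prod_j(1+\mu_j)\exp\Big(\sum_{k=1}^{N-1}\frac{(-\mu_j)^k}{k}\Big).
\end{equation*}
This number vanishes if and only if $1+T$ is not invertible, and its modulus is at most $\exp(C_N\|T\|_N^N)$. If $T=T(z)$ is a holomorphic family in $\sL_N$, then the determinant is holomorphic, and away from its zeros we have
\begin{equation}\label{eq:logder}
 \frac{d}{dz}\log{\det}_N(1+T)=\Tr\Big[T'(1+T)^{-1}-\sum_{k=0}^{N-2}T'(-T)^k\Big].
\end{equation}
The operator in brackets is $T'(-T)^{N-1}(1+T)^{-1}$, which is holomorphic with values in $\sL_1$.

\subsection{Positive pencils}
\begin{definition}\label{def:pencil}
A \emph{positive pencil} is a family $L(\lambda)=L_0+\lambda L_1+\cdots+\lambda^\nu L_\nu$, $\lambda\in\C$, of operators on a Hilbert space $\sH$ with domain $\dom L_0$ such that:
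\begin{enumerate}
 \item[(i)] $L_0$ is selfadjoint, positive and invertible, and $L_0^{-1}\in\sL_p$ for some $p<\infty$.
 \item[(ii)] For $j\geq1$ the operators $L_j$ are symmetric, and $\|L_jv\|\leq C\|L_0^{1-\delta}v\|$ for some $\delta\in(0,1)$.
 \item[(iii)] There is $c>0$ such that $L(\lambda)\geq c$ for all $\lambda\in\R$.
\end{enumerate}
We call $\lambda\in\C$ an \emph{eigenvalue} of the pencil if $\ker L(\lambda)\neq0$.
\end{definition}

Let $L(\lambda)$ be a positive pencil, and set $W(\lambda)=L(\lambda)-L_0$. By~(ii) and interpolation, there is $M$ such that $\|W(\lambda)v\|\leq\frac12\|L_0v\|+C\jb{\lambda}^M\|v\|$. Thus, $L(\lambda)$ is selfadjoint for real $\lambda$. Using~(iii) we also get
\begin{equation}\label{eq:apriori}
 \|(L_0+E)v\|\leq C\jb{\lambda}^M\|(L(\lambda)+E)v\|,\qquad \lambda\in\R,\ E\geq0.
\end{equation}

Fix an integer $N\geq2$ such that $L_0^{-\delta}\in\sL_N$. For $E\geq0$ we introduce the Birman-Schwinger operator and its determinant,
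\begin{equation*}
 T_E(\lambda)=W(\lambda)(L_0+E)^{-1},\qquad F_E(\lambda)={\det}_N\big(1+T_E(\lambda)\big).
\end{equation*}
Note that $1+T_E(\lambda)=(L(\lambda)+E)(L_0+E)^{-1}$. Moreover,
\begin{equation}\label{eq:TE}
 \|T_E(\lambda)\|_N\leq C\jb{\lambda}^\nu\big\|L_0^{1-\delta}(L_0+E)^{-1}\big\|_N,
\end{equation}
and the last factor is bounded and tends to $0$ as $E\to\infty$. In particular, $F_0$ is an entire function of finite order whose zeros are the eigenvalues of the pencil. We list them as $\lambda_j$, with repetition according to the order of the zero. This is the usual algebraic multiplicity (see~\cite{GS, Ma}). By~(iii) none of them is real.

\begin{lemma}\label{lem:logF}
Let $\lambda\in\R$ and $E\geq0$, and let $b\geq1$ be such that $L_0+E\leq b(L(\lambda)+E)$. Then $F_E(\lambda)>0$, and
\begin{equation*}
 |\log F_E(\lambda)|\leq b\,\|T_E(\lambda)\|_N^N.
\end{equation*}
We may always take $b=C\jb{\lambda}^M$.
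\end{lemma}
\begin{proof}
If $\mu$ is an eigenvalue of $T_E(\lambda)$, then $(L(\lambda)+E)v=(1+\mu)(L_0+E)v$ for some $v\neq0$. Taking the inner product with $v$ shows that $\mu$ is real and $1+\mu\geq b^{-1}$. The corresponding factor of the determinant is thus positive. Its logarithm is $\int_0^\mu(-x)^{N-1}(1+x)^{-1}dx$, which has modulus at most $b|\mu|^N$. Summing over $\mu$ gives the estimate. The last assertion follows from~(\ref{eq:apriori}) and the operator monotonicity of the square root.
\end{proof}

As $F_0$ is real on $\R$, the eigenvalues come in conjugate pairs.

We now compare $L(\lambda)$ with the operators $L(\lambda)+kE$. The device is known in physics as Pauli-Villars regularization. For $x>0$ set
\begin{equation}\label{eq:phi}
 \varphi(x)=\int_0^\infty(1-e^{-s})^Ne^{-sx}\frac{ds}{s}=-\sum_{k=0}^N(-1)^k\binom Nk\log(x+k).
\end{equation}
This function is positive and is $\op{O}(x^{-N})$ at infinity, and $\varphi'(x)=-N!\,[x(x+1)\cdots(x+N)]^{-1}$.

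\begin{lemma}\label{lem:PV}
For every $E>0$, the following function of $\lambda\in\R$ is a polynomial:
\begin{equation*}
 \Tr\varphi\big(E^{-1}L(\lambda)\big)+\sum_{k=0}^N(-1)^k\binom Nk\log F_{kE}(\lambda).
\end{equation*}
\end{lemma}
\begin{proof}
For $\lambda\in\R$ and $E\geq0$ set $S=(W(\lambda)+E)L_0^{-1}$ and $D(\lambda,E)={\det}_N(1+S)$. We have $1+S=(L(\lambda)+E)L_0^{-1}$, and $D(\lambda,E)>0$ as in the proof of Lemma~\ref{lem:logF}. Observe that
\begin{equation*}
 (\partial_\lambda S)(1+S)^{-1}=W'(\lambda)(L(\lambda)+E)^{-1}=(\partial_\lambda T_E)(1+T_E)^{-1}.
\end{equation*}
Therefore, by~(\ref{eq:logder}) the function $\partial_\lambda(\log D-\log F_E)$ is the trace of an operator polynomial in $\lambda$. The values of this polynomial are trace-class, and hence so are its coefficients. It follows that $\log D(\lambda,E)-\log F_E(\lambda)$ is a polynomial in $\lambda$ for each $E$.

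Next, we apply~(\ref{eq:logder}) in the variable $E$. Here $(\partial_ES)(1+S)^{-1}=(L(\lambda)+E)^{-1}$, and the other terms are polynomials in $E$ of degree $\leq N-2$. Thus, if $\mu_i$ are the eigenvalues of $L(\lambda)$, then
\begin{equation*}
 \partial_E^N\log D(\lambda,E)=(-1)^{N-1}(N-1)!\Tr\big[(L(\lambda)+E)^{-N}\big]=\sum_i\partial_E^N\log(\mu_i+E).
\end{equation*}
For any smooth function $u$ we have $\sum_k(-1)^k\binom Nku(kE)=(-1)^N\int_{[0,E]^N}u^{(N)}(t_1+\cdots+t_N)dt$. As the terms of the above series have the same sign, we may integrate term by term. We get
\begin{equation*}
 \sum_{k=0}^N(-1)^k\binom Nk\log D(\lambda,kE)=-\sum_i\varphi(E^{-1}\mu_i).
\end{equation*}
Together with the first part this proves the lemma.
\end{proof}

In particular, $\Tr\varphi(E^{-1}L(\lambda))$ has polynomial growth in $\lambda\in\R$.

\subsection{The trace formula}
By a \emph{test function} we shall mean an entire function of the form
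\begin{equation}\label{eq:test}
 f(z)=\int_0^\infty\psi(t)e^{itz}dt,\qquad \psi\in C_c^\infty(0,\infty).
\end{equation}
Such a function decays rapidly in the closed upper half-plane, and its integral over $\R$ against any polynomial is zero. Differentiation is a bijection of the space of test functions.

\begin{proposition}\label{prop:trace}
Let $L(\lambda)$ be a positive pencil and $f$ a test function. For all $E>0$, we have
\begin{equation}\label{eq:trace-E}
 \sum_{\Im\lambda_j>0}f(\lambda_j)=\frac1{2\pi i}\int_\R f'(\lambda)\bigg\{\Tr\varphi\big(E^{-1}L(\lambda)\big)+\sum_{k=1}^N(-1)^k\binom Nk\log F_{kE}(\lambda)\bigg\}d\lambda.
\end{equation}
In particular,
\begin{equation}\label{eq:trace}
 \sum_{\Im\lambda_j>0}f(\lambda_j)=\lim_{E\to\infty}\frac1{2\pi i}\int_\R f'(\lambda)\Tr\varphi\big(E^{-1}L(\lambda)\big)d\lambda.
\end{equation}
\end{proposition}
\begin{proof}
By Hadamard's factorization theorem, for $\ell$ large enough we have $\sum|\lambda_j|^{-\ell}<\infty$ and
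\begin{equation*}
 (\log F_0)^{(\ell)}(\lambda)=(-1)^{\ell-1}(\ell-1)!\sum_j(\lambda-\lambda_j)^{-\ell}.
\end{equation*}
By~(\ref{eq:apriori}) we have $\|(1+T_0(\lambda))^{-1}\|\leq C\jb{\lambda}^M$ on $\R$. A Neumann series then gives $|\Im\lambda_j|\geq c\jb{\lambda_j}^{-M-\nu}$. Treating separately the terms with $|\lambda_j|\leq2\jb{\lambda}$, we deduce that $\sum|\lambda-\lambda_j|^{-\ell}$ has polynomial growth on $\R$. So does $\log F_0$ by Lemma~\ref{lem:logF}.

Let $g$ be the test function such that $g^{(\ell-1)}=f$. We integrate by parts, and then close the contour in the upper half-plane in each term. This gives
\begin{equation*}
 \int_\R f'\log F_0\,d\lambda=-(\ell-1)!\sum_j\int_\R\frac{g(\lambda)\,d\lambda}{(\lambda-\lambda_j)^\ell}=-2\pi i\sum_{\Im\lambda_j>0}f(\lambda_j).
\end{equation*}
As $f'$ annihilates polynomials, (\ref{eq:trace-E}) now follows from Lemma~\ref{lem:PV}. By Lemma~\ref{lem:logF} and~(\ref{eq:TE}) the terms with $k\geq1$ tend to $0$ as $E\to\infty$. This yields~(\ref{eq:trace}).
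\end{proof}

\section{Analytic Hypoellipticity on Stratified Groups}\label{sec:groups}
In this section, we answer Question~A. We attach a family of positive pencils to each group which is not a M\'etivier group. We then show that the right-hand side of~(\ref{eq:trace}) does not vanish identically for this family.

\subsection{Rockland operators}
Let $G$ be a stratified group. Thus, $G$ is connected and simply connected, and $[\fg_1,\fg_j]=\fg_{j+1}$ for all $j$, with $\fg_r\neq0$ and $\fg_{r+1}=0$. Set $n=\dim\fg_1$ and $\fn=\fg_2\oplus\cdots\oplus\fg_r$. The dilations $\delta_\rho$ act on $\fg_j$ by $\rho^j$, and $Q=\sum j\dim\fg_j$ is the homogeneous dimension. Haar measure is the image under $\exp$ of the product of Lebesgue measures on $\fg_1$ and $\fn$.

A \emph{positive Rockland operator} is a hypoelliptic left-invariant differential operator $A$ which is homogeneous of some degree $\nu>0$ and is non-negative on $C_c^\infty(G)$. Sub-Laplacians are examples. We will use the following known result.

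\begin{proposition}[{\cite[Chapter~4]{FS}, \cite{AER}; see also~\cite[Chapter~4]{FR}}]\label{prop:heat}
Let $A$ be a positive Rockland operator. There are Schwartz functions $p_s=s^{-Q/\nu}p_1\circ\delta_{s^{-1/\nu}}$, $s>0$, with the following property. For every unitary representation $\pi$ of $G$, the operator $\pi(A)$ is non-negative and essentially selfadjoint on smooth vectors, and
\begin{equation*}
 e^{-s\pi(A)}=\pi(p_s):=\int_Gp_s(g)\pi(g)dg.
\end{equation*}
\end{proposition}

Let $D$ be a left-invariant operator which is homogeneous of degree $j$. Then $\pi(D)\pi(p_s)=\pi(\tilde Dp_s)$, where $\tilde D$ is a right-invariant operator of the same degree. Thus, with a constant independent of $\pi$, we have
\begin{equation}\label{eq:smoothing}
 \big\|\pi(D)e^{-s\pi(A)}\big\|\leq C_Ds^{-j/\nu},\qquad s>0.
\end{equation}

Away from the identity we define $K(g)=\int_0^\infty p_s(g)s^{-1}ds$. This function is continuous and homogeneous of degree $-Q$. If $|\cdot|$ is a homogeneous norm, then $\int_0^\infty|p_s(g)|s^{-1}ds\leq C|g|^{-Q}$. As $\fn$ has homogeneous dimension $Q-n$, it follows that
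\begin{equation}\label{eq:Kbound}
 \int_\fn\int_0^\infty\big|p_s(\exp(X+Y))\big|\frac{ds}{s}dY\leq C|X|^{-n},\qquad X\in\fg_1\setminus0.
\end{equation}

Each $\xi\in\fg_1^*$, extended by zero on $\fn$, defines a character $\exp X\mapsto e^{i\xi(X)}$. In this representation $A$ acts by a scalar $\sigma(\xi)$. We call $\sigma$ the \emph{principal symbol} of $A$. It is a homogeneous polynomial of degree $\nu$ which is positive on $\fg_1^*\setminus0$. For any such polynomial we set
\begin{equation*}
 K_\sigma(X)=\int_0^\infty\bigg((2\pi)^{-n}\int_{\fg_1^*}e^{-i\xi(X)-s\sigma(\xi)}d\xi\bigg)\frac{ds}{s},\qquad X\in\fg_1\setminus0.
\end{equation*}
Applying Proposition~\ref{prop:heat} to characters and using Fourier inversion, we get
\begin{equation}\label{eq:Ksigma}
 \int_\fn K\big(\exp(X+Y)\big)dY=K_\sigma(X).
\end{equation}

\begin{remark}\label{rmk:Ksigma}
If $\sigma$ is a quadratic form, then the inner integral defining $K_\sigma$ is a Gaussian, and so $K_\sigma>0$. In general, the formula $\log\sigma=\int_0^\infty(e^{-s}-e^{-s\sigma})s^{-1}ds$ shows that $K_\sigma$ agrees on $\fg_1\setminus0$ with the Fourier transform of $-(2\pi)^{-n}\log\sigma$. Thus, $K_\sigma>0$ whenever $\sigma$ is a product of positive definite quadratic forms.
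\end{remark}

\subsection{A family of representations}\label{subsec:reps}
From now on we assume that $G$ is not a M\'etivier group. We define an integer $a\in\{2,3\}$ and a form $\tau\in\fg_a^*\setminus0$ as follows.
\begin{itemize}
 \item \emph{Case I.} There is $\tau\in\fg_2^*\setminus0$ such that $\tau([\cdot,\cdot])$ is degenerate on $\fg_1$. We fix such a form and set $a=2$.
 \item \emph{Case II.} There is no such form. Then $r\geq3$. We fix any $\tau\in\fg_3^*\setminus0$ and set $a=3$.
\end{itemize}
In both cases we extend $\tau$ by zero on the other layers, and we set
\begin{equation*}
 \fk=\big\{X\in\fg_1;\ \tau([X,\fg_{a-1}])=0\big\}.
\end{equation*}
This is a proper subspace of $\fg_1$. In Case~I it is non-zero by assumption.

\begin{lemma}\label{lem:algebra}
In Case~II we have $\fk\neq0$. For every $X\in\fk\setminus0$, the bilinear form $B_X(x,y)=\tau([x,[y,X]])$ on $\fg_1$ is symmetric, and its radical is $\fk$.
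\end{lemma}
\begin{proof}
Let $X\in\fg_1\setminus0$. No non-zero element of $\fg_2^*$ annihilates $[X,\fg_1]$, and so $\ad X:\fg_1\to\fg_2$ is onto. As $X$ lies in its kernel, we get $\dim\fg_2<\dim\fg_1$. Since $\fk$ is the kernel of a linear map $\fg_1\to\fg_2^*$, it is non-zero.

Let $X\in\fk\setminus0$. Jacobi's identity gives $B_X(x,y)-B_X(y,x)=\tau([[x,y],X])=0$. As $[\fg_1,X]=\fg_2$, a vector $x$ is in the radical of $B_X$ if and only if $\tau([x,\fg_2])=0$.
\end{proof}

We write $\fg_1=\fk\oplus\fl\oplus\fv$. In Case~I we take $\fl$ and $\fv$ to be transverse Lagrangian subspaces of a complement of $\fk$. In Case~II we take $\fl=0$. Set $d=\dim\fv$ and $\fh=\fk\oplus\fl\oplus\fn$. In both cases $\fh$ is an ideal of codimension $d$ such that $\tau([\fh,\fh])=0$, and the form $\tau([\cdot,\cdot])$ has rank $2d$ on $\fg$. Thus, $\fh$ is a polarization for $\tau$.

Let $\pi$ be the representation induced by the character $\exp H\mapsto e^{i\tau(H)}$ of $\exp\fh$. It acts by right translations, and we realize it on $L_2(\fv)$ by restricting functions to $\exp\fv$. By Kirillov's theory (see~\cite[\S2.2 and \S4.2]{CG}) it is irreducible. Moreover, for every Schwartz function $u$ the operator $\pi(u)$ is trace-class, its kernel is the Schwartz function
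\begin{equation*}
 (x,y)\longmapsto\int_\fh u\big(\exp(-x)\exp(H)\exp(y)\big)e^{i\tau(H)}dH,
\end{equation*}
and $u\mapsto\Tr\pi(u)$ is a tempered distribution. We fix $Z\in\fg_a$ with $\tau(Z)=1$. Then $\pi(\exp zZ)=e^{iz}$ for all $z\in\R$.

\begin{lemma}\label{lem:character}
There are continuous functions $J:\fk\setminus0\to\C\setminus0$ and $\Theta:(\fk\setminus0)\times\fn\to\R$ with the following properties.
\begin{enumerate}
 \item $J$ is homogeneous of degree $\leq0$, and $\Theta(\rho X,\delta_\rho Y)=\rho^a\Theta(X,Y)$ for $\rho>0$.
 \item Let $u$ be a Schwartz function such that $u(g)=0$ whenever the $\fk$-component of $\log g$ lies in some fixed neighborhood of $0$. Then
 \begin{equation*}
  \Tr\pi(u)=\int_\fk\int_\fn u\big(\exp(X+Y)\big)J(X)e^{i\Theta(X,Y)}dYdX.
 \end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
We integrate the kernel over the diagonal and change $H$ into $e^{\ad x}H$. This gives
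\begin{equation}\label{eq:diag}
 \Tr\pi(u)=\int_\fv\bigg(\int_\fh u(\exp H)e^{i\tau(e^{\ad x}H)}dH\bigg)dx.
\end{equation}
Write $H=X+S+Y$ with $X\in\fk$, $S\in\fl$ and $Y\in\fn$.

In Case~I the phase is $\tau(Y)+\tau([x,S])$, and the second term is a perfect pairing between $\fv$ and $\fl$. Fourier inversion gives the result with $\Theta=\tau(Y)$ and $J$ a positive constant.

In Case~II the phase is $\tau(Y)+\beta_Y(x)+\frac12B_X(x,x)$. Here $\beta_Y(x)=\tau([x,Y])$ depends only on the $\fg_2$-component of $Y$. By Lemma~\ref{lem:algebra} the form $B_X$ is non-degenerate on $\fv$ for $X\neq0$. We identify $\fv$ with $\R^d$ and $B_X$ with a symmetric matrix. Insert a factor $e^{-\epsilon|x|^2/2}$ in~(\ref{eq:diag}) and integrate first in $x$. The resulting Gaussian integral has modulus at most
\begin{equation*}
 (2\pi)^{d/2}|\det(\epsilon-iB_X)|^{-1/2}\leq(2\pi)^{d/2}|\det B_X|^{-1/2},
\end{equation*}
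which is bounded on the support of $u$. Letting $\epsilon\to0$ we obtain the result with
\begin{equation*}
 J(X)=(2\pi)^{\frac d2}|\det B_X|^{-\frac12}e^{\frac{i\pi}4\op{sgn}B_X},\qquad \Theta(X,Y)=\tau(Y)-\frac12\beta_Y\cdot B_X^{-1}\beta_Y.
\end{equation*}
Under dilations $\tau(Y)$, $\beta_Y$ and $B_X$ have degrees $3$, $2$ and $1$, respectively. This gives~(1).
\end{proof}

We extend each $\lambda\in\fk^*\otimes\C$ by zero on $\fl\oplus\fv\oplus\fn$, and we set
\begin{equation*}
 \chi_\lambda(\exp X)=e^{-i\lambda(X)},\qquad \pi_\lambda=\chi_\lambda\,\pi.
\end{equation*}
The representations $\pi_\lambda$ have the same smooth vectors. They are unitary when $\lambda$ is real.

\begin{lemma}\label{lem:is-pencil}
Let $A$ be a positive Rockland operator, and let $\zeta,\eta\in\fk^*$. Then $z\mapsto\pi_{\zeta+z\eta}(A)$ extends from smooth vectors to a positive pencil $L(z)$. For real $z$ we have $e^{-sL(z)}=\pi(\chi_{\zeta+z\eta}\,p_s)$.
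\end{lemma}
\begin{proof}
For real $\lambda$ we have $\pi_\lambda(Z)=i$, and so~(\ref{eq:smoothing}) gives $\|e^{-s\pi_\lambda(A)}\|\leq Cs^{-a/\nu}$. Taking $s$ large shows that $\pi_\lambda(A)\geq c>0$, uniformly in $\lambda$. Let $L_0$ be the closure of $\pi_\zeta(A)$. As the character of $\pi$ is tempered, $\Tr e^{-sL_0}$ grows at most like a power of $s^{-1}$ as $s\to0$. Thus, $L_0^{-1}$ is in some Schatten class.

The operator $A$ is a homogeneous noncommutative polynomial of degree $\nu$ in elements of $\fg_1$, and $\pi_{\zeta+z\eta}(X)=\pi_\zeta(X)-iz\eta(X)$. Therefore, $\pi_{\zeta+z\eta}(A)=\sum z^j\pi_\zeta(A_j)$, where $A_j$ is homogeneous of degree $\nu-j$. The operators $L_j=\pi_\zeta(A_j)$ are symmetric, since the sum is symmetric for all real $z$. By~(\ref{eq:smoothing}) we have $\|L_je^{-sL_0}\|\leq Cs^{-1+j/\nu}e^{-cs/2}$. Let $0<\delta<1/\nu$. The formula
\begin{equation*}
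 L_0^{\delta-1}=\Gamma(1-\delta)^{-1}\int_0^\infty s^{-\delta}e^{-sL_0}ds
\end{equation*}
then gives $\|L_jv\|\leq C\|L_0^{1-\delta}v\|$ for $j\geq1$ and all smooth vectors $v$. These vectors form a core for $L_0$, and so the $L_j$ extend to $\dom L_0$. For real $z$ the operator $L(z)$ is a selfadjoint extension of $\pi_{\zeta+z\eta}(A)$, and hence it is its closure. This gives~(iii) in Definition~\ref{def:pencil} and the formula for $e^{-sL(z)}$.
\end{proof}

\subsection{Existence of eigenvalues}
The following is the main step.

\begin{proposition}\label{prop:existence}
Let $A$ be a positive Rockland operator with principal symbol $\sigma$. Assume that $K_\sigma(X_0)\neq0$ for some $X_0\in\fk\setminus0$. Then at least one of the pencils of Lemma~\ref{lem:is-pencil} has an eigenvalue.
\end{proposition}
\begin{proof}
Fix $\eta\in\fk^*$ with $\eta(X_0)>0$. Given $\zeta\in\fk^*$, let $L(z)$ be the corresponding pencil and $z_j$ its eigenvalues. Let $f$ and $\psi$ be as in~(\ref{eq:test}). By Fourier inversion,
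\begin{equation*}
 w(\exp X):=\frac1{2\pi i}\int_\R f'(z)\chi_{\zeta+z\eta}(\exp X)dz=\eta(X)\psi(\eta(X))e^{-i\zeta(X)},\qquad X\in\fg.
\end{equation*}
The map $z\mapsto\chi_{\zeta+z\eta}\,p_s$ from $\R$ to the Schwartz space is continuous and has polynomial growth. Thus,
\begin{equation*}
 \frac1{2\pi i}\int_\R f'(z)\Tr e^{-sL(z)}dz=\Tr\pi(wp_s).
\end{equation*}
By~(\ref{eq:phi}) we have $\Tr\varphi(E^{-1}L(z))=\int_0^\infty(1-e^{-sE})^N\Tr e^{-sL(z)}s^{-1}ds$. The integrand is positive and the integral has polynomial growth in $z$. Therefore, Fubini's theorem applies, and~(\ref{eq:trace}) becomes
\begin{equation*}
 \sum_{\Im z_j>0}f(z_j)=\lim_{E\to\infty}\int_0^\infty(1-e^{-sE})^N\Tr\pi(wp_s)\frac{ds}{s}.
\end{equation*}

We evaluate $\Tr\pi(wp_s)$ by Lemma~\ref{lem:character}. The slab $\{X\in\fk;\ \eta(X)\in\op{supp}\psi\}$ stays away from the origin. On it $J$ is bounded and $|X|^{-n}$ is integrable, since $\dim\fk<n$. In view of~(\ref{eq:Kbound}) we may pass to the limit by dominated convergence. We obtain
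\begin{equation}\label{eq:Poisson}
 \sum_{\Im z_j>0}f(z_j)=\int_\fk e^{-i\zeta(X)}\eta(X)\psi(\eta(X))J(X)\Phi(X)dX,
\end{equation}
where the integral converges absolutely, and
\begin{equation*}
 \Phi(X):=\int_\fn K\big(\exp(X+Y)\big)e^{i\Theta(X,Y)}dY.
\end{equation*}
The function $\Phi$ is continuous on $\fk\setminus0$.

Suppose that there is no eigenvalue for any $\zeta\in\fk^*$. Then~(\ref{eq:Poisson}) says that the integrable function $\eta\,\psi(\eta)J\Phi$ has zero Fourier transform. As $\psi$ is arbitrary and $J$ has no zeros, $\Phi$ vanishes on the half-space $\{\eta>0\}$. However, the homogeneity of $K$ and $\Theta$, dominated convergence and~(\ref{eq:Ksigma}) give
\begin{equation*}
 \rho^n\Phi(\rho X_0)=\int_\fn K\big(\exp(X_0+Y)\big)e^{i\rho^a\Theta(X_0,Y)}dY\longrightarrow K_\sigma(X_0)\neq0\qquad\text{as $\rho\to0^+$}.
\end{equation*}
This is a contradiction.
\end{proof}

\subsection{Non-analytic solutions}
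Recall that a smooth function is in the Gevrey class of order $\beta\geq1$ if, in exponential coordinates, it locally satisfies $|\partial^\alpha u|\leq C^{|\alpha|+1}(\alpha!)^\beta$. The order $\beta=1$ corresponds to analytic functions. The passage from eigenvalues to singular solutions in the next proof is classical (see~\cite{He, Ch2}).

\begin{theorem}\label{thm:groups}
Let $G$ be a stratified group which is not a M\'etivier group, and let $a$ and $\fk$ be as in~\S\ref{subsec:reps}. Let $A$ be a positive Rockland operator such that $K_\sigma$ does not vanish identically on $\fk\setminus0$. Then there is a solution of $AU=0$ near the identity which is not in the Gevrey class of order $\beta$ on any neighborhood of the identity, for any $\beta<a$. In particular, $A$ is not analytic hypoelliptic.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:existence} there are $\lambda=\zeta+z\eta$ and a unit vector $v$ such that $L(z)v=0$. Set $u(g)=\langle\pi_\lambda(g)v,v\rangle$. If $v'$ is a smooth vector, then $A\langle\pi_\lambda(\cdot)v',v\rangle=\langle\pi_\lambda(\cdot)L(z)v',v\rangle$. Letting $v'\to v$ in the graph norm of $L_0$ shows that $Au=0$ in the sense of distributions. By homogeneity, $A(u\circ\delta_\rho)=0$ for all $\rho>0$.

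We have $|u(\delta_\rho g)|\leq\exp(\rho|\Im\lambda(\log g)|)$. Therefore,
\begin{equation*}
 U(g)=\int_0^\infty e^{-\rho}u(\delta_\rho g)d\rho
\end{equation*}
converges locally uniformly on the open set $\{|\Im\lambda(\log g)|<1\}$, and $AU=0$ there. Moreover, $U(\exp tZ)=\int_0^\infty e^{-\rho+it\rho^a}d\rho$. The $k$-th derivative of this function at $t=0$ has modulus $(ak)!\geq(k!)^a$. This rules out every order $\beta<a$.
\end{proof}

The principal symbol of a sub-Laplacian is a positive definite quadratic form, and so $K_\sigma>0$. Combining Theorem~\ref{thm:groups} with M\'etivier's theorem quoted in the introduction, we get the answer to Question~A.

\begin{corollary}\label{cor:classification}
A sub-Laplacian on a stratified group $G$ is analytic hypoelliptic if and only if $G$ is a M\'etivier group. In particular, it is never analytic hypoelliptic when $G$ has step~$\geq3$.
\end{corollary}

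\begin{corollary}\label{cor:generic}
Let $G$ be a stratified group which is not a M\'etivier group, and let $\nu\geq2$ be even. In the cone of homogeneous polynomials of degree $\nu$ that are positive on $\fg_1^*\setminus0$, there is a dense open subset with the following property: no positive Rockland operator with principal symbol in this subset is analytic hypoelliptic. The subset contains all products of positive definite quadratic forms.
\end{corollary}
\begin{proof}
Fix $X_0\in\fk\setminus0$, a Euclidean norm on $\fg_1$, and $\chi\in C_c^\infty(\fg_1^*)$ equal to $1$ near $0$. By Remark~\ref{rmk:Ksigma},
\begin{equation*}
 -(2\pi)^nK_\sigma(X_0)=\int e^{-i\xi(X_0)}\Big\{\chi\log\sigma+|X_0|^{-2n}(-\Delta_\xi)^n\big[(1-\chi)\log\sigma\big]\Big\}d\xi.
\end{equation*}
The integral converges absolutely. It is holomorphic in the coefficients of $\sigma$ as long as $\Re\sigma>0$ on $\fg_1^*\setminus0$. Thus, $K_\sigma(X_0)$ is real analytic on the cone, which is open and convex. It is positive at products of positive definite quadratic forms. Hence $\{\sigma;\ K_\sigma(X_0)\neq0\}$ is open and dense, and Theorem~\ref{thm:groups} applies on it.
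\end{proof}

\begin{remark}
By a result of Derridj-Zuily~\cite{DZ}, solutions of a sub-Laplacian on a group of step $r$ are in the Gevrey class of order $r$. Thus, the threshold $a=3$ is optimal for the groups of step~3 in Case~II.
\end{remark}

\begin{remark}\label{rmk:examples}
In Case~II a graded ideal that meets $\fg_1\setminus0$ contains $\fn$. Thus, if $n>2$, then passing to a graded quotient leads neither to Case~I nor to the Engel group. One example is the complex Engel group regarded as a real group. For another, let $q(x)=2x_1^2-x_2^2-x_3^2$, and let $b$ be a homogeneous quadratic vector field on $\R^3$ with $\op{curl}b=\nabla q$. The operators $\partial_j+ib_j$ and $iq$ generate a stratified algebra with layers of dimensions $4$, $3$ and $1$. Every $\tau\in\fg_2^*$ is given by evaluation at a point $x$, and the Pfaffian of $\tau([\cdot,\cdot])$ is $|\nabla q(x)|^2$. Hence we are in Case~II. The pencil is $(-i\nabla+b)^2+(q-\lambda)^2$, with $q$ indefinite.
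\end{remark}

\section{Weyl's Law for Nonlinear Eigenvalues}\label{sec:Weyl}
In this section, we answer Question~B. The trace formula gives the asymptotics of sums over the eigenvalues in the upper half-plane. We then show that these eigenvalues accumulate along a single ray, which allows us to count them.

\subsection{Statement of the result}
Let $d\geq1$, and let $P$ be a real polynomial on $\R^d$ of degree $m\geq2$ with $P_m>0$ on $\R^d\setminus0$. Let $L_0=-\Delta+P^2$ be the selfadjoint operator with form domain $\sQ=\{u\in H^1(\R^d);\ |x|^mu\in L_2\}$, and set $L(\lambda)=L_0-2\lambda P+\lambda^2$. We keep the notation~(\ref{eq:kappa}), and we put
\begin{equation*}
 \theta_0=\frac{\pi}{2(m+1)},\qquad\text{so that}\quad m\theta_0=\frac\pi2-\theta_0,\quad \kappa\theta_0=\frac{\pi d}{2m}.
\end{equation*}

\begin{theorem}\label{thm:Weyl}
The pencil $-\Delta+(P-\lambda)^2$ has infinitely many eigenvalues. They are non-real and come in conjugate pairs. Let $(\lambda_j)_{j\geq0}$ be those in the upper half-plane, ordered by modulus and repeated according to multiplicity. Then
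\begin{equation*}
 \lim_{j\to\infty}j^{-\frac1\kappa}\lambda_j=v_P^{-\frac1\kappa}e^{im\theta_0}.
\end{equation*}
In particular, the total number of eigenvalues of modulus $\leq R$ is asymptotic to $2v_PR^\kappa$.
\end{theorem}

\subsection{The pencil on the real axis}
For $\lambda\in\R$ we denote by $\sN(L(\lambda);\mu)$ the number of eigenvalues of $L(\lambda)$ below $\mu$.

\begin{lemma}\label{lem:real}
The following holds.
\begin{enumerate}
 \item $L(\lambda)$ is a positive pencil with $\delta=\frac12$, and $L_0^{-1/2}\in\sL_{\kappa,\infty}$.
 \item For all $\lambda\in\R$ and $\mu>0$, we have $\sN(L(\lambda);\mu)\leq C\mu^{d/2}(\jb{\lambda}+\sqrt\mu)^{d/m}$.
 \item For all $y\in\R$ and $\mu>0$, we have
 \begin{equation*}
  \lim_{R\to\infty}R^{-\kappa}\sN\big(L(Ry);\mu R^2\big)=(2\pi)^{-d}\vol\big\{(x,\xi);\ |\xi|^2+(P_m(x)-y)^2<\mu\big\}.
 \end{equation*}
\end{enumerate}
\end{lemma}
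\begin{proof}
All translates of $P-\lambda$ have principal part $P_m$, and so they stay away from $0$ in the space of polynomials of degree $\leq m$. The unit sphere of this space is compact, and non-zero polynomials vanish only on null sets. Hence there is $c_1>0$ such that $|P-\lambda|\geq c_1$ on at least half of each unit cube, for every real $\lambda$. Poincar\'e's inequality on each cube then gives $L(\lambda)\geq c>0$.

In proving~(2) we may therefore assume that $\mu\geq c$. We have $(P-\lambda)^2\geq\mu$ outside a cube of side $\ell=C(\jb{\lambda}+\sqrt\mu)^{1/m}$. Neumann bracketing gives $\sN(L(\lambda);\mu)\leq(1+\ell\sqrt\mu)^d\leq C(\ell\sqrt\mu)^d$, which is~(2). For $\lambda=0$ it follows that $L_0^{-1/2}\in\sL_{\kappa,\infty}$. As $\|Pv\|\leq\|L_0^{1/2}v\|$, we obtain~(1).

By scaling, $R^{-2}L(Ry)$ is unitarily equivalent to $-h^2\Delta+(R^{-1}P(R^{1/m}x)-y)^2$, where $h^{-d}=R^\kappa$. As $R\to\infty$ the potential converges locally uniformly to $(P_m-y)^2$, and it exceeds $\mu$ outside a fixed cube. Thus, (3) is the semiclassical Weyl's law given by Dirichlet-Neumann bracketing (see~\cite[\S XIII.15]{RS}).
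\end{proof}

We fix an integer $N>\kappa$. The following upper bound is standard (compare~\cite{AR}).

\begin{lemma}\label{lem:upper}
For all $R>0$, the pencil has at most $CR^\kappa$ eigenvalues of modulus $\leq R$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:real} the operator
\begin{equation*}
 \sK=\begin{pmatrix}2PL_0^{-1}&-L_0^{-1/2}\\ L_0^{-1/2}&0\end{pmatrix}
\end{equation*}
is in $\sL_{\kappa,\infty}$. By Weyl's inequalities its eigenvalues are $\op{O}(j^{-1/\kappa})$. Multiplying $1-\lambda\sK$ on both sides by unipotent triangular matrices that are polynomial in $\lambda$ turns it into $(1+T_0(\lambda))\oplus1$. Thus, the eigenvalues of the pencil are the inverses of the non-zero eigenvalues of $\sK$, with the same multiplicities (see~\cite{GS, Ma}).
\end{proof}

\begin{proposition}\label{prop:asymptotics}
Let $f$ and $\psi$ be as in~(\ref{eq:test}). Then
\begin{equation*}
 \lim_{R\to\infty}R^{-\kappa}\sum_{\Im\lambda_j>0}f\Big(\frac{\lambda_j}R\Big)=(2\pi)^{-d}\iint f\big(P_m(x)+i|\xi|\big)dxd\xi=\Gamma(1+\kappa)v_Pe^{i\kappa\theta_0}\int_0^\infty\psi(t)\frac{dt}{t^\kappa}.
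\end{equation*}
\end{proposition}
\begin{proof}
Let $R\geq1$ and $\alpha\geq1$. We apply~(\ref{eq:trace-E}) to $f(\cdot/R)$ with $E=\alpha R^2$, and we substitute $\lambda=Ry$.

We first estimate the determinants. As $L_0^{-1/2}\in\sL_{\kappa,\infty}$, we have $\|(L_0+E)^{-1/2}\|_N^N\leq CE^{(\kappa-N)/2}$. Moreover,
\begin{equation*}
 \|W(\lambda)(L_0+E)^{-1/2}\|\leq2|\lambda|+\lambda^2E^{-1/2}.
\end{equation*}
Since $L_0\leq2L(\lambda)+2\lambda^2$, we may take $b=2+2\lambda^2E^{-1}$ in Lemma~\ref{lem:logF}. Using these bounds with $kE$ in place of $E$, we get
\begin{equation}\label{eq:error}
 R^{-\kappa}\big|\log F_{k\alpha R^2}(Ry)\big|\leq C\alpha^{(\kappa-N)/2}\jb{y}^{2N+2},\qquad 1\leq k\leq N.
\end{equation}

For the main term we write
\begin{equation*}
 \Tr\varphi\big(\alpha^{-1}R^{-2}L(Ry)\big)=\int_0^\infty\sN\big(L(Ry);\alpha\mu R^2\big)|\varphi'(\mu)|d\mu.
\end{equation*}
Here $|\varphi'(\mu)|\leq C\mu^{-1}(1+\mu)^{-N}$. For fixed $\alpha$, parts~(2) and~(3) of Lemma~\ref{lem:real} allow us to use dominated convergence in $(\mu,y)$. Thus, after division by $R^\kappa$, the main term of~(\ref{eq:trace-E}) converges to
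\begin{equation*}
 I(\alpha)=(2\pi)^{-d}\iint\bigg(\frac1{2\pi i}\int_\R f'(y)\,\varphi\Big(\frac{|\xi|^2+(P_m(x)-y)^2}{\alpha}\Big)dy\bigg)dxd\xi.
\end{equation*}
If $\Im z>0$, then integration by parts and Cauchy's formula give $\int_\R f'(y)\log|y-z|^2dy=-2\pi if(z)$. In view of~(\ref{eq:phi}) this yields
\begin{equation*}
 I(\alpha)=\sum_{k=0}^N(-1)^k\binom Nk(2\pi)^{-d}\iint f\Big(P_m(x)+i\sqrt{|\xi|^2+k\alpha}\Big)dxd\xi.
\end{equation*}
As $\alpha\to\infty$ the terms with $k\geq1$ tend to $0$. So does the contribution of~(\ref{eq:error}), uniformly in $R$. This proves the first equality.

For $t>0$ and $\Re z>0$, homogeneity gives
\begin{equation*}
 (2\pi)^{-d}\iint e^{-t|\xi|-zP_m(x)}dxd\xi=\Gamma(1+\kappa)v_P\,t^{-d}z^{-d/m}.
\end{equation*}
Take $z=\epsilon-it$, integrate against $\psi(t)$, and let $\epsilon\to0$. This gives the second equality.
\end{proof}

\subsection{Location of the eigenvalues}
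We use the complex scaling of Aguilar-Combes~\cite{AC} together with Hunziker's distortion~\cite{Hu}.

\begin{lemma}\label{lem:distortion}
For each $\theta_1\in(0,\theta_0)$ there is $\epsilon_1>0$ with the following property. Let $-\theta_1<\theta<\theta_1$, and let $\gamma(x)=x+v(x)$, where $v\in C_c^\infty(\R^d,\C^d)$ and $\|dv\|_\infty\leq\epsilon_1$. Set $J=\det d\gamma$ and $B=J(d\gamma)^{-1}(d\gamma^T)^{-1}$. If $\lambda$ is an eigenvalue of the pencil, then there is $u\in\sQ\setminus0$ such that
\begin{equation}\label{eq:weak}
 \int\Big\{B\nabla u\cdot\nabla\overline{u'}+Je^{2i\theta}\big(P(e^{i\theta}\gamma(x))-\lambda\big)^2u\overline{u'}\Big\}dx=0\qquad\forall u'\in\sQ.
\end{equation}
\end{lemma}
\begin{proof}
Replace $v$ by $z_1\Re v+z_2\Im v$, where $z_1,z_2\in\C$ have modulus $<2$, and let $\theta$ range over the strip $|\Re\theta|<\theta_1$. The form in~(\ref{eq:weak}) then defines a holomorphic family of bounded operators from $\sQ$ to its antidual. Multiply it by $e^{-i(m+1)\theta}$. If $\epsilon_1$ is small, then the real part of the gradient term is bounded below by a positive multiple of $\|\nabla u\|^2$. The potential becomes $e^{i(m+1)\theta}P_m^2+\op{O}(\jb{x}^{2m-1})$. Thus, the form is coercive up to a compact perturbation, and we have a family of Fredholm operators of index $0$.

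Suppose that $\theta$ is purely imaginary and $z_1,z_2$ are real. Then $e^{i\theta}\gamma$ is a diffeomorphism of $\R^d$, and~(\ref{eq:weak}) is the pullback of the equation $L(\lambda)u=0$. Hence the operator is not invertible for these parameters. By the analytic Fredholm theorem, applied to each of the three variables in turn, it is nowhere invertible. It remains to take $(z_1,z_2)=(1,i)$.
\end{proof}

\begin{proposition}\label{prop:rays}
For every $\epsilon>0$, all but finitely many eigenvalues in the upper half-plane satisfy $|\arg\lambda-m\theta_0|<\epsilon$.
\end{proposition}
\begin{proof}
We may assume that $\epsilon<\theta_0$. Let $\lambda=Re^{i\omega}$ be an eigenvalue with $0<\omega<\pi$ and $|\omega-m\theta_0|\geq\epsilon$. We shall reach a contradiction when $R$ is large. Below $\op{o}(1)$ refers to $R\to\infty$, and is uniform in $x$ and $\omega$.

Suppose first that $\omega\leq m\theta_0-\epsilon$, and take $\theta=\omega/m$. The polynomial $\tilde P(y)=\lambda^{-1}P(e^{i\theta}R^{1/m}y)$ has principal part $P_m$, and its other coefficients are $\op{O}(R^{-1/m})$. We have $y\cdot\nabla P_m=mP_m\neq0$ on the shell $\{\frac12\leq P_m\leq2\}$. By the implicit function theorem there is a smooth complex-valued function $\phi$ on this shell, whose $C^1$-norm is $\op{O}(R^{-1/m})$, such that $\tilde P((1+\phi(y))y)=P_m(y)$. Fix a cutoff $\chi$ supported in the interior of the shell and equal to $1$ near $\{P_m=1\}$. Set $\tilde\gamma(y)=(1+\chi(y)\phi(y))y$. Then
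\begin{equation*}
 \tilde P(\tilde\gamma(y))-1=(P_m(y)-1)(1+\op{o}(1))\qquad\text{on $\R^d$}.
\end{equation*}
Indeed, there is no error near $\{P_m=1\}$, and elsewhere $|P_m(y)-1|\geq c\jb{y}^m$. We apply Lemma~\ref{lem:distortion} with $\gamma(x)=R^{1/m}\tilde\gamma(R^{-1/m}x)$. Here $B=1+\op{o}(1)$, and the potential in~(\ref{eq:weak}) is $e^{2i(m+1)\theta}(P_m(x)-R)^2(1+\op{o}(1))$. Take $u'=u$, multiply by $e^{-i(m+1)\theta}$, and take real parts. We get
\begin{equation*}
 \big(\cos((m+1)\theta)-\op{o}(1)\big)\int\Big\{|\nabla u|^2+(P_m-R)^2|u|^2\Big\}dx\leq0.
\end{equation*}
As $(m+1)\theta\leq\frac\pi2-\epsilon$, this forces $u=0$ for large $R$.

Suppose now that $\omega\geq m\theta_0+\epsilon$. We take $\theta=\theta_0-\frac\epsilon2$ and $v=0$. The potential in~(\ref{eq:weak}) is $w^2$, where
\begin{equation*}
 w(x)=e^{i\theta}\big(P(e^{i\theta}x)-\lambda\big)=e^{i(m+1)\theta}P_m(x)+Re^{i(\theta+\omega-\pi)}+\op{O}(\jb{x}^{m-1}).
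\end{equation*}
Both $(m+1)\theta$ and $\theta+\omega-\pi$ have absolute value at most $\frac\pi2-\frac\epsilon2$. Hence, for large $R$,
\begin{equation*}
 \Re w\geq c|w|,\qquad |w|\geq c(R+|x|^m),\qquad |\nabla w|=\op{o}(1)|w|.
\end{equation*}
Taking $u'=u/\overline w$ gives
\begin{equation*}
 0=\Re\int\Big\{\frac{|\nabla u|^2}w+w|u|^2-\frac{\nabla w\cdot\nabla u}{w^2}\overline u\Big\}dx\geq(c-\op{o}(1))\int\Big\{\frac{|\nabla u|^2}{|w|}+|w||u|^2\Big\}dx.
\end{equation*}
Again $u=0$ for large $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Weyl}}
By Lemma~\ref{lem:real} the pencil is positive, and so its eigenvalues are non-real and come in conjugate pairs. On the closed upper half-plane consider the measures
\begin{equation*}
 \mu_R=R^{-\kappa}\sum_{\Im\lambda_j>0}\delta_{\lambda_j/R}.
\end{equation*}
By Lemma~\ref{lem:upper} we have $\mu_R(\{|z|\leq\rho\})\leq C\rho^\kappa$ for all $\rho>0$. Thus, this family is vaguely relatively compact. Let $\mu$ be a limit point as $R\to\infty$. It satisfies the same bound. By Proposition~\ref{prop:rays} it is supported on the ray $z=\rho e^{im\theta_0}$, and we regard it as a measure in the variable $\rho\geq0$.

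Test functions decay rapidly, and so we may pass to the limit in $\int f\,d\mu_R$. On the ray we have $itz=-te^{-i\theta_0}\rho$. As $\psi$ is arbitrary, Proposition~\ref{prop:asymptotics} shows that
\begin{equation*}
 \int_0^\infty e^{-\zeta\rho}d\mu(\rho)=\Gamma(1+\kappa)v_P\,\zeta^{-\kappa}
\end{equation*}
for all $\zeta=te^{-i\theta_0}$ with $t>0$. By analytic continuation this holds for $\Re\zeta>0$. The uniqueness of Laplace transforms then gives $\mu([0,\rho])=v_P\rho^\kappa$.

The limit point is thus unique, and it gives no mass to the unit circle. It follows that $\#\{j;\ |\lambda_j|\leq R\}\sim v_PR^\kappa$. In particular, there are infinitely many eigenvalues, and $|\lambda_j|\sim(j/v_P)^{1/\kappa}$. As $\arg\lambda_j\to m\theta_0$ by Proposition~\ref{prop:rays}, the theorem follows. \qed

\begin{remark}\label{rmk:Connes}
As $\kappa m\theta_0=\pi d/2$, Theorem~\ref{thm:Weyl} gives $j\lambda_j^{-\kappa}\to(-i)^dv_P$. Suppose that $\kappa$ is an integer, and let $\sK$ be as in the proof of Lemma~\ref{lem:upper}. By the eigenvalue formula of~\cite{Po} recalled in the introduction, the operator $\sK^\kappa\in\sL_{1,\infty}$ is measurable, and its Connes' integral is
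\begin{equation*}
 \big((-i)^d+i^d\big)v_P=2v_P\cos(\pi d/2).
\end{equation*}
Thus, this integral vanishes exactly when $d$ is odd, although the number of eigenvalues obeys the same law in all dimensions.
\end{remark}

\end{document}
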